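\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\s}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tl}{\widetilde{\ell}}

\begin{document}

\title{INTERACTING MARKOV LOOPS\\ BELOW DIMENSION FOUR}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We renormalize the quartic self-interaction of a Poisson ensemble of Markov
loops for every intensity and every spectral dimension smaller than four,
assuming only an upper bound on the heat kernel. The estimates are uniform in
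the cutoff and in the volume, and give non trivial continuum limits along
subsequences.
\end{abstract}

\section{Introduction}

Symanzik \cite{Sy} proposed to construct the $N$-component $\phi^4$ field as a
gas of Brownian loops which repel each other where they meet. In this picture
$N=2\alpha$ is only an intensity, and can be any positive number. The free gas
is the loop ensemble of \cite{LW}. Le Jan \cite{LJ} showed that its centered
occupation field $\tl$ exists when the Green function is Hilbert-Schmidt, and
constructed the renormalized powers of $\tl$ in the plane (see also
\cite{LMR}). He suggested in his final remarks that they should lead to local
interactions, as in constructive field theory.

Suppose the heat kernel is of order $t^{-\theta}$, so that the spectral
dimension is $2\theta$. The field $\tl$ exists for $\theta<2$, but its
renormalized square exists only for $\theta<4/3$. As $\theta$ approaches $2$,
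the number of divergent mass corrections in the perturbation series tends to
infinity. We show that the interaction $g\int\ell^2$ can nevertheless be
renormalized \emph{for all $\theta<2$ and all $\alpha>0$} (theorem \ref{main}).
The only assumption is $p_t(x,y)\le Kt^{-\theta}$ for $t\le1$. No distance,
symmetry of the space, lower bound or regularity of the heat kernel is used.
This covers Symanzik's gas in $\mathbb{R}^3$ for every real $N>0$, stable loops
in the whole subcritical range, and loops on fractals.

The earlier constructions concern integer values of $N$. Ultraviolet stability
of $\phi^4_3$ is due to Glimm and Jaffe \cite{GJ}. Stochastic quantization gives
the field on $\mathbb{R}^3$ \cite{GH}, on compact three-manifolds \cite{BDFT},
and for the fractional Laplacian in the whole subcritical range \cite{DGR}. On
spaces with sub-Gaussian heat kernels it has been carried out when Wick ordering
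suffices \cite{CY}. These methods need the field $\phi$, which does not exist
for general $\alpha$. See \cite{BR} and \cite{LJ2} for the related question of
reflection positivity. The work closest to ours is that of Brydges, Fr\"ohlich
and Sokal \cite{BFSo}, who constructed weakly coupled $\phi^4_3$ for $N=1,2$
from the random walk representation of \cite{BFSp}. We borrow from them the idea
of closing a priori bounds by continuity in the coupling constant. Cutting a
path into two weakly interacting halves is familiar from the Edwards model
\cite{We}, \cite{Bo}.

The restriction to $N=1,2$ in \cite{BFSo}, and also in \cite{BHH}, comes from
the second Griffiths inequality, by which a positive potential decreases the
two-point function. Our main tool, theorem \ref{comp}, replaces it for every
$\alpha$. A potential penalizes a path directly, but it also removes loops which
were repelling that path. However, a removed loop starting from a point of the
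path looks at first like the future of the path itself. The path can therefore
profit from the removal only where it is likely to be killed soon. Summing over
scales, its gain in time $t$ is of order $gt^{2-\theta}$, whatever the potential.
Once this is known, one normalization condition takes care of all divergences,
and no diagrams are needed.

We work on finite spaces, with constants independent of the space, and pass to
the continuum in the last section. As in \cite{GH} and \cite{DGR}, limits are
taken along subsequences. We do not prove their uniqueness.

\section{Interacting loops on finite spaces}

Notations: A \textsl{network} is a finite set $X$ with a strictly positive
measure $m$ and a conservative Markov generator $-A$, symmetric in $L^2(m)$.
Scalar products, $L^p$ norms and kernels refer to $m$, and $\|\cdot\|$ is the
operator norm on $L^2(m)$. The kernel $p_t$ of $P_t=e^{-tA}$ is assumed to
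satisfy
\begin{equation}
p_t(x,y)\le Kt^{-\theta}\qquad(0<t\le1),\tag{H}
\end{equation}
with $K\ge1$ and $1<\theta<2$. Smaller exponents are included, since (H) weakens
as $\theta$ increases. We set $G_0=(1+A)^{-1}$.

A path $\gamma$ has a duration $|\gamma|$, positions $\gamma(u)$, and
restrictions $\gamma_u$ to $[0,u]$. Its occupation field $\widehat\gamma$ is
defined by $\s{f}{\widehat\gamma}=\int f(\gamma(u))du$. We usually omit the hat,
so that $\gamma+\gamma'$ and $V+g\gamma$ are sums of functions on $X$. We write
$\E_x$ for the expectation of the chain started at $x$, and
$\PP_t^{x,y}[\Phi]=\E_x[\Phi(\gamma_t);\gamma(t)=y]/m(y)$.

\subsection{The loop gas}

Let $\ell$ be the total occupation field of the Poisson ensemble of intensity
$\alpha\mu$, where
\[
\mu=\int_0^\infty\frac{e^{-t}}{t}\sum_xm(x)\,\PP_t^{x,x}\,dt .
\]
We recall from \cite{LJ} that $\E e^{-\s{V}{\ell}}=\det(I+G_0V)^{-\alpha}$. For
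$\alpha=N/2$ with $N$ an integer, $\ell$ has the law of $\frac12|\phi|^2$, where
$\phi$ consists of $N$ independent Gaussian fields of covariance $G_0$.

Given $g>0$ and a function $a$, set
\[
H(\ell)=\frac g2\s{\ell}{\ell}+\s{a}{\ell},\qquad
Z(V)=\E\,e^{-H(\ell)-\s{V}{\ell}} .
\]
\emph{The letters $U$ and $V$ always denote non negative functions.} Let $\EE_V$
be the expectation with density $e^{-H(\ell)-\s V\ell}/Z(V)$, and let
$\rho_V=\EE_V\ell$. The index $V$ is omitted when $V=0$. The \textsl{loop gas}
is the ensemble under $\EE$, and $\tl=\ell-\rho$ is its centered occupation
field. For $\alpha=N/2$ this is the model with interaction
$\frac g8|\phi|^4+\frac a2|\phi|^2$.

\subsection{The weight of a path}

A path added to the gas receives the weight
\[
z_V(\gamma)=e^{-H(\gamma)-\s V\gamma}\,Z(V+g\gamma)/Z(V).
\]
Directly from this definition,
\begin{gather}
z_V(\gamma+\gamma')=z_V(\gamma)\,z_{V+g\gamma}(\gamma'),\label{coc}\\
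\log z_V(\gamma)=-H(\gamma)-\s V\gamma
-g\int_0^1\s{\rho_{V+rg\gamma}}{\gamma}\,dr.\label{logz}
\end{gather}
Mecke's formula for Poisson processes and the shift invariance of $\mu$ give
\begin{equation}
\EE_V[\ell(x)F(\ell)]=\alpha\int_0^\infty e^{-t}\,
\PP_t^{x,x}\big[z_V(\gamma)\,\EE_{V+g\gamma}F(\ell+\gamma)\big]dt.\label{mecke}
\end{equation}
We define
\[
Q^V_{x,t}[\Phi]=\E_x[z_V(\gamma_t)\Phi(\gamma_t)],\qquad
c^V_t(x,y)=\PP_t^{x,y}[z_V],\qquad G=\int_0^\infty e^{-t}c_t\,dt.
\]
The kernels $c_t^V$ are symmetric, but they do not form a semigroup. The
correlation functions of the gas are
\[
S_n(f)=\int z(\gamma^1+\dots+\gamma^n)\prod_{i=1}^n\mu_f(d\gamma^i),
\]
where $\mu_f=\sum_{x,y}f(x)f(y)m(x)m(y)\int_0^\infty e^{-t}\PP^{x,y}_tdt$. Thus
$S_1(f)=\s f{Gf}$, and $S_n=S_1^n$ in a free gas. For $\alpha=N/2$, the moment
of order $2n$ of one component of $\s f\phi$ equals $(2n-1)!!\,S_n(f)$
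(\cite{BFSp}, \cite{Dy}).

\begin{theorem}
\label{main}
Fix $\theta<2$, $K$, $\alpha>0$ and $g>0$. On every network satisfying (H) there
is a function $a$, invariant under the automorphisms of the network, with the
following properties. The number $\lambda\ge1$ and the constants depend only on
$\theta,K,\alpha,g$ and on the parameters indicated.
\begin{enumerate}
\item[a)] $G1=1/\lambda$. For $t\le1$, $c_t(x,y)\le Ct^{-\theta}$ and
$\|c_t-P_t\|\le Ct^{(2-\theta)/4}$.
\item[b)] $\Var\s f\ell\le C\|f\|_2^2$ and
$|S_n(f)|\le(C\|f\|_1\|f\|_\infty)^n$.
\item[c)] For every $M$ and every $f$ with $|f|\le M$,
\[
\EE\,e^{\s f\tl}\le e^{C(M)\,m(X)} .
\]
\item[d)] For all $\varepsilon>0$ and $n$,
$S_n(1)\le e^{C(\varepsilon)m(X)}(\varepsilon S_1(1))^n$. If $m(X)\le M$, then
$\Var\s1\ell\ge1/C(M)$.
\item[e)] There is $g_0=g_0(\theta,K,\alpha)>0$ such that for $g\le g_0$ one can
take $\lambda=1$. In that case, if $\|f\|_1\le1$ and $\|f\|_\infty\le1$,
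\[
\big|S_2(f)-S_1(f)^2+g\|G_0f\|_4^4\big|\le Cg^{5/4},
\]
with $C$ independent of $g$.
\end{enumerate}
\end{theorem}

Part a) says that the original process is recovered at short times. Part c)
allows any bounded change of the mass, of either sign. Parts d) and e) say that
the interaction survives in the limit.

It is enough to treat $g\le g_0$ and $\lambda=1$. Indeed, replacing $(A,m)$ by
$(A/\lambda,\lambda^\theta m)$ preserves (H) and turns $g$ into
$g\lambda^{\theta-2}$, which is small for large $\lambda$. The unit killing rate
of the new network is a rate $\lambda$ on the old one, and $\lambda-1$ is
absorbed in $a$. From now on $g\le g_0\le1$. The number $g_0$ and the constants
$C$ depend only on $\theta,K,\alpha$. Constants $C_p$ depend also on an integer
$p\ge1$, and constants $C_X$ on the network. We set
\[
\beta=1-\theta/2,\qquad k=\lceil1/\beta\rceil,\qquad \bar t=\max(t^\beta,t).
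\]

We will need one qualitative fact. Let $\mathcal O$ be the set of pairs $(g,a)$
such that either $g>0$, or $g=0$ and $1+A+a$ is positive definite.

\begin{lemma}
\label{cont}
On a fixed network, each moment of $\ell$ under $\EE_V$ is bounded uniformly in
$V$, locally uniformly on $\mathcal O$. Hence $\log z_V(\gamma)$ is locally
Lipschitz on $\mathcal O$, uniformly in $V$ and in $|\gamma|\le1$.
\end{lemma}

\begin{proof}
Weighting the Poisson ensemble by $e^{-\s V\ell}$ amounts to thinning it. So
$\EE_VF=\E[Fe^{-H}(\ell')]/\E[e^{-H}(\ell')]$ for a field $\ell'\le\ell$, and
the denominator is bounded below. If $F$ is a polynomial and $g$ stays away from
zero, $Fe^{-H}$ is bounded. Near a point with $g=0$ we have
$1+A+a-\varepsilon\ge\varepsilon(1+A)$ for some $\varepsilon\in(0,1)$. The
numerator is then at most a constant times
\[
\E e^{-\s{a-\varepsilon}{\ell'}}
=\Big(\frac{\det(1+A+V)}{\det(1+A+V+a-\varepsilon)}\Big)^\alpha
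\le\varepsilon^{-\alpha|X|}.
\]
The derivatives of $\rho_V$ in $(g,a)$ are covariances, so the last assertion
follows from (\ref{logz}).
\end{proof}

\section{Intersections of paths}

In this section and the next one we assume that, for all $V$ and all
$0<t\le1$,
\begin{equation}
c_t^V1\le2,\qquad c_t1\ge\tfrac12,\qquad c_t\le200Kt^{-\theta},\qquad
c_t^V\le2c_t+1.\tag{B}
\end{equation}
The last two inequalities hold pointwise on $X\times X$. In section
\ref{mass} we find a function $a$ for which (B) is true.

By (\ref{coc}), the weight of several pieces of paths can be factorized in any
order. Each piece then has a weight $z_{V'}$, where $V'$ is determined by the
pieces placed before it. By reversibility, a piece can be grown from either of
its ends. As (B) is uniform in $V$, the pieces can be integrated out one at a
time, beginning with the last. We use this constantly. For instance, for all
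$t>0$,
\begin{equation}
c_t^V1\le2^{t+1},\qquad c_t^V\le C2^tq(t\wedge1),\qquad
\text{where }q(t)=\min\Big(t^{-\theta},\frac1{\min m}\Big).\label{long}
\end{equation}
In particular $\rho_V=\alpha\int e^{-t}c_t^V(x,x)dt\le C_X$.

\subsection{Covariance of the occupation field}

\begin{lemma}
\label{cov}
For all $V$, $|\Cov_V(\ell(x),\s f\ell)|\le C\|f\|_\infty$. There is a
symmetric kernel $\Gamma\ge0$, independent of $V$, such that $\Gamma1\le C$ and
\[
|\Cov_V(\ell(x),\ell(y))|\le\Gamma(x,y)+C .
\]
\end{lemma}

\begin{proof}
By (\ref{mecke}),
\begin{equation}
\Cov_V(\ell(x),\s f\ell)=\alpha\int_0^\infty e^{-t}\PP_t^{x,x}
\big[z_V(\gamma)\big(\s f\gamma+\s f{\rho_{V+g\gamma}-\rho_V}\big)\big]dt.
\label{covf}
\end{equation}
Hence $D(x)=\sup_V|\Cov_V(\ell(x),\s f\ell)|$ is finite. Moreover
\begin{equation}
\s f{\rho_{V+U}-\rho_V}=-\int_0^1\Cov_{V+rU}(\s f\ell,\s U\ell)\,dr .\label{drho}
\end{equation}
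Therefore $D\le\sup_Vb_V(|f|+gD)$, where
$b_V(x,y)=\alpha\int e^{-t}\PP_t^{x,x}[z_V(\gamma)\widehat\gamma(y)]dt$.

By time reversal we may count twice the visits to $y$ at times $u\le t/2$.
Integrating out the rest of the loop, and then $t$, gives
\[
b_V\le C\int_0^\infty e^{-u}(u\wedge1)^{1-\theta}c_u^V\,du .
\]
Since $\theta<2$, we get $b_V1\le C$, and the first assertion follows for small
$g$. We also get $b_V\le b+C$, where $b=C\int_0^1u^{1-\theta}c_u\,du$ is
symmetric and $b1\le C$. Put $\Gamma=\sum_{j\ge0}g^jb^{j+1}$, so that
$\Gamma=b+gb\Gamma$. Take $f=1_{\{y\}}/m(y)$ and $M=\max(D-\Gamma(\cdot,y))^+$.
Then
\[
D(x)\le b(x,y)+C+g\big(b\Gamma(x,y)+C\,\Gamma1(y)+CM\big).
\]
So $M\le C+CgM$, and $M\le C$.
\end{proof}

With the constant of the lemma, define the symmetric operator
$JU=U+\Gamma U+C\s1U$. From (\ref{logz}) and (\ref{drho}),
\begin{equation}
\Big|\log\frac{z_{V+U}(\gamma)}{z_V(\gamma)}+\s U\gamma\Big|\le g\s{JU-U}\gamma,
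\qquad
\Big|\log\frac{z_{V+U}(\gamma)}{z_V(\gamma)}\Big|\le\s{JU}\gamma .\label{J}
\end{equation}

\subsection{Moments}

We measure the size of a potential by
\[
[U]=\sup_{V,\,x,\,0<t\le1}\ t^{-\beta}\int_0^tc_u^VJU(x)\,du .
\]
This quantity is increasing, subadditive and homogeneous in $U$.

\begin{lemma}
\label{mom}
For all $V,x,t$ and $p$,
\[
Q^V_{x,t}\big[\s{JU}\gamma^p\big]\le C_p2^t([U]\bar t\,)^p,\qquad
Q^V_{x,t}\big[[\gamma]^p\big]\le C_p2^t\,\bar t^{\,p}.
\]
\end{lemma}

\begin{proof}
Cutting the path into $\lceil t\rceil$ pieces reduces both bounds to $t\le1$. The
first one follows by ordering the $p$ times and integrating them out one by one.

For the second we may assume $p>1/\beta$. Put $F=(I+\Gamma)\widehat\gamma$, so
that $\|F\|_1\le Ct$, and $R(u)=u^{1-\beta}\sup_{V,x}c_u^VF(x)$. Then
$[\gamma]\le C\sup_{u\le1}R(u)+Ct$. For $u\ge t$,
\[
R(u)\le Ctu^{1-\beta-\theta}=Ctu^{\beta-1}\le Ct^\beta .
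\]
For $u<t$, choose $w=2^{-j}t$ with $2w<u\le4w$. Apply the last inequality of (B)
to the final piece of duration $w$, and then H\"older's inequality:
\[
c_u^VF\le c^V_{u-w}(2c_wF+Ct)\le Cw^{-\theta/p}\|c_wF\|_p+Ct .
\]
Now $c_wF(y)=\int_0^th(y,\gamma(v))dv$, where $h=c_w(I+\Gamma)$. This kernel is
bounded by $Cw^{-\theta}$, and its two marginals are bounded by $C$. So
$c_v^{V}h(y,\cdot)\le C(v\vee w)^{-\theta}$ for all $V$. Order the $p$ times in
$(c_wF(y))^p$. Each of the last $p-1$ contributes $Cw^{1-\theta}$, and the first
one contributes $Ct$ after summation in $y$. Thus
\[
Q^V_{x,t}\big[\|c_wF\|_p^p\big]\le C_p\,t\,w^{(1-\theta)(p-1)} .
\]
The norm of $w^{1-\beta-\theta/p}\|c_wF\|_p$ in $L^p(Q^V_{x,t})$ is therefore at
most $C_pw^\beta(t/w)^{1/p}$. The sum over $j$ is at most $C_pt^\beta$.
\end{proof}

For two paths set $I=g\s{J\gamma'}{\gamma''}$. By (\ref{coc}) and (\ref{J}),
\begin{equation}
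e^{-I}\le\frac{z_V(\gamma'+\gamma'')}{z_V(\gamma')z_V(\gamma'')}\le e^I.\label{I}
\end{equation}
Let $w$ denote either the numerator or the denominator of this ratio.

\begin{corollary}
Let $\gamma'$ and $\gamma''$ be paths of the chain of durations $s$ and $t$.
Suppose $\gamma'$ starts at a given point and $\gamma''$ at a point determined
by $\gamma'$. Then
\begin{equation}
\E[wI^p]\le C_p2^{s+t}(g\bar s\bar t\,)^p.\label{free}
\end{equation}
In particular, the two weights differ by at most $C2^{s+t}g\bar s\bar t$ in
$L^1$. If $\gamma'$ and $\gamma''$ are the halves of a path of duration $t\le1$,
\begin{equation}
\PP_t^{x,y}[wI^p]\le C_pt^{-\theta}(gt^{2\beta})^p.\label{pin}
\end{equation}
\end{corollary}

\begin{proof}
For (\ref{free}), apply the first bound of lemma \ref{mom} to $\gamma''$ and the
second one to $\gamma'$. The $L^1$ estimate follows from (\ref{I}) and
$|u-v|\le(u+v)|\log(u/v)|$.

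In (\ref{pin}), $I$ is a sum of four terms, each of which involves two quarters
of the path. For a given term, select a quarter which is not involved. Grow the
quarters preceding it from $x$, grow those following it from $y$, and place the
selected one last. It contributes $Ct^{-\theta}$, and the others are estimated as
before.
\end{proof}

\section{Adding a potential}

We now compare $z_V$ with $z$ for an arbitrary $V$, which is fixed throughout
this section. The bound (\ref{J}) is not sufficient, since $V$ can be as large
as we like.

\subsection{Stopped paths}

\begin{lemma}
\label{stop}
Let $\zeta$ be a stopping time, possibly randomized. If $[U]\le1$ and $s\le1$,
\[
\E_x[z_U(\gamma_\zeta);\,\zeta\le2]\le C,\qquad
\E_x[z(\gamma_\zeta);\,\zeta\le s,\ \s{JU}{\gamma_\zeta}>1]\le Cs .
\]
\end{lemma}

\begin{proof}
For any $U'\ge0$ and $u\le1$, (\ref{J}) gives
\[
c_u^{U'}1(x)\ge Q_{x,u}[1-\s{JU'}\gamma]\ge\tfrac12-2[U']u^\beta .
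\]
This is at least $\frac14$ if $u\le2r$, where $r=(16(1+[U']))^{-k}$. Take
$U'=U+g\gamma_\zeta$. For $s\le2$, the Markov property and (\ref{coc}) give
\[
z_U(\gamma_\zeta)\le\frac4{sr}\int_0^{sr}
\E_x[z_U(\gamma_{\zeta+u})\,|\,\mathcal F_\zeta]\,du .
\]
Hence, for any increasing function $\Phi\ge0$ of the occupation field,
\[
\E_x[z_U(\gamma_\zeta)\Phi(\gamma_\zeta);\,\zeta\le s]\le
\frac Cs\int_0^{2s}Q^U_{x,v}\big[\Phi(\gamma)(1+[U]+g[\gamma])^k\big]dv .
\]
The first bound is the case $\Phi=1$, $s=2$. For the second, use the weight $z$
and $\Phi=\s{JU}\gamma^k$. In both cases we conclude by lemma \ref{mom}, the
Cauchy-Schwarz inequality and $\beta k\ge1$.
\end{proof}

\subsection{The loops removed by the potential}

Let $W\ge0$ be a function, and $\xi$ an independent exponential variable of mean
one. Let $\zeta$ be the time at which $\s{V+W}{\gamma_u}$ reaches $\xi$, and
\[
\kappa_s(x)=\E_x[z(\gamma_\zeta);\,\zeta\le s].
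\]
By lemma \ref{stop}, $\kappa_s\le C$ for $s\le1$. We choose $W$ so that it
bounds the effect of $V$ on the density of loops.

\begin{lemma}
\label{W}
There is a function $W\ge0$ such that $W=C_0g\int_0^1q(s)\kappa_s\,ds$ and, for
all $U$,
\[
g|\rho_{V+U}-\rho_U|\le W+Cg(1+[U])^k .
\]
The constant $C_0$ depends only on $\theta,K,\alpha$.
\end{lemma}

\begin{proof}
Let $W\ge0$ be arbitrary for the moment. Let $F\ge0$ be the least number such
that $g|\rho_{V+U}-\rho_U|\le W+F(1+[U])^k$ for all $U$. It is finite. By
(\ref{logz}),
\begin{equation}
\Big|\log\frac{z_{V+U}(\gamma)}{z_U(\gamma)}+\s V\gamma\Big|
\le\s W\gamma+Y(\gamma),\label{Y}
\end{equation}
where $Y(\gamma)=F|\gamma|(1+[U]+g[\gamma])^k$. We use this in
\[
\rho_{V+U}(x)-\rho_U(x)=\alpha\int_0^\infty e^{-t}\PP_t^{x,x}[z_{V+U}-z_U]\,dt .
\]
The durations $t>2$ contribute at most $C$. For $t=2s\le2$, we have
\[
|z_{V+U}-z_U|\le(z_{V+U}+z_U)\big(1\wedge\s{V+W}\gamma+Y(\gamma)\big).
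\]
The last factor is at most $C$ times the sum of its values on the two halves of
the loop. The halves play the same role by time reversal. Integrating out one of
them, we obtain
\begin{equation}
\PP_{2s}^{x,x}\big[|z_{V+U}-z_U|\big]\le Cq(s)\sum_{U'=U,\,V+U}
Q^{U'}_{x,s}\big[1\wedge\s{V+W}\gamma+Y(\gamma)\big].\label{half}
\end{equation}

By lemma \ref{mom}, the term $Y$ contributes at most $C(1+F)s(1+[U])^k$ to each
expectation, and so do the paths with $Y(\gamma)>1$ or $\s{JU}\gamma>1$. For the
other paths, bound $1\wedge\s{V+W}\gamma$ by twice the conditional probability
that $\zeta\le s$ and $\xi\le1$. On this event
$\s{V+W}{\gamma_\zeta}\le1$, so (\ref{Y}) and (\ref{J}) give
\[
z_{U'}(\gamma_\zeta)\le e^2z_U(\gamma_\zeta)\le e^3z(\gamma_\zeta).
\]
Integrating out the path after $\zeta$, we see that these paths contribute at
most $4e^3\kappa_s(x)$. Altogether,
\begin{equation}
g|\rho_{V+U}-\rho_U|\le C_0g\int_0^1q(s)\kappa_s\,ds+Cg(1+F)(1+[U])^k,\label{self}
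\end{equation}
because $\int_0^1sq(s)ds\le C$. The constants do not depend on $W$.

The map $W\mapsto C_0g\int_0^1q(s)\kappa_sds$ is continuous, and bounded since
$q\le C_X$. By Brouwer's theorem it has a fixed point. For this $W$,
(\ref{self}) says that $F\le Cg(1+F)$. So $F\le Cg$.
\end{proof}

The function $W$ has no uniform bound. But it is large only where a path is
killed quickly:

\begin{lemma}
\label{gain}
For all $U$, $x$ and $t\le1$,
\[
\int_0^t\E_x\big[z_U(\gamma_u)e^{-\s{V+W}{\gamma_u}}W(\gamma(u));\
[U+g\gamma_u]\le1\big]du\le Cgt^{2\beta}.
\]
\end{lemma}

\begin{proof}
We can assume $[U]\le1$. Let $T_s$ be the left side with $\kappa_s$ in place of
$W$. Clearly $T_s\le Ct$. If $[U']\le1$, then (\ref{J}) and lemma \ref{stop} give
\[
\kappa_s(y)\le e\,\E_y[z_{U'}(\gamma_\zeta);\,\zeta\le s]+Cs .
\]
Use this with $y=\gamma(u)$ and $U'=U+g\gamma_u$. By (\ref{coc}), the Markov
property and the lack of memory of $\xi$,
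\[
T_s\le e\int_0^t\E_x[z_U(\gamma_\zeta);\,u<\zeta\le u+s]\,du+Cs
\le es\,\E_x[z_U(\gamma_\zeta);\,\zeta\le2]+Cs .
\]
So $T_s\le C(s\wedge t)$, and
$\int_0^1s^{-\theta}(s\wedge t)ds\le Ct^{2-\theta}=Ct^{2\beta}$.
\end{proof}

\subsection{A comparison theorem}

Call a path \textsl{exceptional} if
$z_V(\gamma)>e^{1/10}e^{-\s V\gamma}z(\gamma)$.

\begin{theorem}
\label{comp}
Assume (B). For all $V$, $x$, $p$ and $t\le1$,
\begin{equation}
Q^V_{x,t}[\gamma\text{ is exceptional}\,]\le C_p(gt^\beta)^p .\label{exc}
\end{equation}
Moreover $c_t^V1\le e^{1/10}c_t1+Cg$ and $c_t^V\le2c_t+C_p\,g\,t^p$.
\end{theorem}

\begin{proof}
The paths with $g[\gamma]>1$ have mass at most $C_p(gt^\beta)^p$. For the others,
(\ref{Y}) holds with $U=0$ and $Y\le Cg\le1/20$. Such a path can be exceptional
only if $\s W\gamma>1/20$. The indicator of this event is at most
\[
20^pp!\int_{0<u_1<\dots<u_p<t}1_{\{\s W{\gamma_{u_p}}\le1/20\}}
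\prod_iW(\gamma(u_i))\,du_i .
\]
Integrate out the path after $u_p$, keeping the condition
$g[\gamma_{u_p}]\le1$. By (\ref{Y}) we then have
$z_V(\gamma_{u_p})\le e\,z(\gamma_{u_p})e^{-\s{V+W}{\gamma_{u_p}}}$. As in
Khas'minskii's lemma, we apply lemma \ref{gain} to $u_p,\dots,u_1$ in turn, with
$U=g\gamma_{u_{i-1}}$ and $u_0=0$. This proves (\ref{exc}), and the bound on
$c_t^V1$ follows.

Consider now a path from $x$ to $y$, with halves $\gamma'$ and $\gamma''$. If
neither half is exceptional and $I\le1/10$, two uses of (\ref{I}) give
$z_V(\gamma)\le e^{4/10}z(\gamma)\le2z(\gamma)$. If one half is exceptional,
integrate out the other and use (\ref{exc}). If $I>1/10$, use (\ref{pin}). These
two cases contribute at most $C_pt^{-\theta}(gt^\beta)^p$, for every $p$.
\end{proof}

\section{Mass renormalization}
\label{mass}

We fix the counterterm by prescribing the susceptibility at every point:
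\begin{equation}
G1=1 .\tag{N}
\end{equation}
We first show that (B) and (N) together imply a strict form of (B).

\subsection{Total mass}

Put $h_s=e^{-s}c_s1$. For $s\le1$, (N) and (\ref{free}) give, uniformly on $X$,
\[
h_s=e^{-s}c_sG1=\int_0^\infty e^{-s-t}c_{s+t}1\,dt+O(gs^\beta)
=1-\int_0^sh_u\,du+O(gs^\beta).
\]
By Gronwall's lemma, $h_s=e^{-s}+O(gs^\beta)$. That is,
\begin{equation}
|c_s1-1|\le Cgs^\beta\qquad(s\le1).\label{one}
\end{equation}

\subsection{Energy}

For a symmetric kernel $c\ge0$, let $\Lambda[c]f=(c1)f-cf$. Its quadratic form is
\[
\s f{\Lambda[c]f}=\tfrac12\sum_{x,y}c(x,y)(f(x)-f(y))^2m(x)m(y),
\]
which increases with $c$. Put $\Lambda_t=\Lambda[c_t]$, $B_t=\Lambda_t/t$ and
$\delta_t=g^{1/2}t^\beta$. Since $X$ is finite, $B_t\to A$ as $t\to0$.

Let $t\le\frac12$, and split a path of duration $2t$ into its halves. By
(\ref{free}), the event $I>\delta_t$ has mass at most
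$C\delta_t^{k+1}\le Ct\delta_t$ for both weights. So by (\ref{I}) we have
pointwise
\[
c_{2t}\le e^{\delta_t}c_t^2+r_t,\qquad c_t^2\le e^{\delta_t}c_{2t}+r_t,
\]
where $c_t^2$ is the operator square, $r_t\ge0$ is symmetric, and
$r_t1\le Ct\delta_t$. On the other hand, expanding the square around the
intermediate point,
\[
\s f{\Lambda[c^2]f}=\sum_{x,y}c1(y)\,c(x,y)(f(x)-f(y))^2m(x)m(y)-\|\Lambda[c]f\|_2^2 .
\]
By (\ref{one}), $\Lambda[c_t^2]$ therefore lies between the two operators
$(2\pm C\delta_t)\Lambda_t-\Lambda_t^2$.

The spectrum of $\Lambda_t$ is contained in $[0,1+C\delta_t]$, because
$\|c_t-c_{t/2}^2\|\le C\delta_t$. On this interval
$2u-u^2\ge2u/(1+u)-C\delta_tu$. We conclude that, as quadratic forms,
\[
(1-C\delta_t)B_t(1+tB_t)^{-1}-C\delta_t\le B_{2t}\le(1+C\delta_t)B_t+C\delta_t .
\]
Let $t\le T\le1$. Inversion reverses the order of positive operators, and
$(1+\frac{Tu}{1+tu})^{-1}\le(1+Tu)^{-1}+t/T$ for $u\ge0$. Hence
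\[
\|(1+TB_{2t})^{-1}-(1+TB_t)^{-1}\|\le C(\delta_t+t/T).
\]
Summing this over $t/2,t/4,\dots$, we find that $(1+TB_t)^{-1}$ is within
$C(\delta_t+t/T)$ of $(1+TA)^{-1}$. The function $u\mapsto e^{1-1/u}$ on $[0,1]$
has a smooth compactly supported extension. By Fourier inversion it is Lipschitz
on symmetric operators. Therefore
\[
\|e^{-TB_t}-P_T\|\le C(\delta_t+t/T).
\]

Take $t=T/n$ with $n=\lceil\delta_T^{-1/2}\rceil$. For $j<n$, (\ref{free}) bounds
both marginals of $|c_{(j+1)t}-c_{jt}c_t|$ by $C\delta_T$. Also
$\|c_t\|\le1+C\delta_T$. So, in operator norm,
\[
c_T=c_t^n+O(n\delta_T)=(1-\Lambda_t)^n+O(n\delta_T)=e^{-TB_t}+O(n\delta_T+1/n).
\]
This proves the first part of the following

\begin{proposition}
\label{improve}
Assume (B) and (N). For $t\le1$, $\|c_t-P_t\|\le Cg^{1/4}t^{\beta/2}$. Moreover
\[
c_t^V1\le\tfrac32,\qquad c_t1\ge\tfrac34,\qquad c_t\le160Kt^{-\theta},\qquad
c_t^V\le2c_t+\tfrac12 .
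\]
\end{proposition}

\begin{proof}
Of these four inequalities, all but the third follow from (\ref{one}) and
theorem \ref{comp}. By (B), $c_{s+t}\le2c_sc_t+2$, and so
$c_{3t}\le4c_t^3+10$. Pointwise,
\[
c_t^3=c_tP_tc_t+c_t(c_t-P_t)c_t\le4Kt^{-\theta}+Cg^{1/4}t^{-\theta},
\]
since $\|c_t(x,\cdot)\|_2^2\le Ct^{-\theta}$. For $T=3t\le1$ this gives
$T^\theta c_T\le144K+10+Cg^{1/4}$.
\end{proof}

\subsection{Existence of the counterterm}

\begin{proposition}
For each $g\le g_0$ there is a function $a$, invariant under automorphisms, for
which (B) and (N) hold.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the space of invariant functions. Condition (B) consists of
bounds on four suprema or infima, and these are continuous on $\mathcal O$ by
lemma \ref{cont}. Let $\Omega$ be the set of $(g,a)\in\mathcal O$, with
$g\le g_0$ and $a\in\mathcal A$, for which the four bounds are strict. It is
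relatively open in $[0,g_0]\times\mathcal A$ and contains $(0,0)$.

On $\Omega$ we have $\rho_V\le C_X$, so $|\log z(\gamma)+\s a\gamma|\le C_Xg$ for
$|\gamma|\le1$. Hence
\[
\tfrac12e^{-C_Xg}\le e^{-(A+a)}1\le2e^{C_Xg}.
\]
Considering the paths which do not jump, we see that $a$ is bounded below.
Considering the first holding time, we then see that it is bounded above. At a
limit point of $\Omega$ with $g=0$ we have $\|e^{-(A+a)}\|\le2$, so
$1+A+a\ge1-\log2>0$. Thus $\overline\Omega$ is a compact subset of $\mathcal O$,
on which (B) holds.

The map $(g,a)\mapsto G1-1\in\mathcal A$ is continuous on $\overline\Omega$, by
(\ref{long}) and dominated convergence. For $g=0$ we have $G=(1+A+a)^{-1}$. The
only zero is then $a=0$, where the derivative $-G_0$ is invertible. By
proposition \ref{improve}, there is no zero on the relative boundary of $\Omega$.
By homotopy invariance, the Brouwer degree on every section of $\Omega$ is
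$\pm1$, and every section contains a zero.
\end{proof}

We fix this function $a$. Parts a) and b) of theorem \ref{main} now follow from
proposition \ref{improve}, lemma \ref{cov} and (\ref{long}).

\subsection{First order in the coupling constant}

We prove part e). For $t>1$, (\ref{free}) gives
$\|c_t-c_{t-1}c_1\|\le Cgt2^t$. By induction
$\|c_t-P_t\|\le Cg^{1/4}t2^t$, and so $\|G-G_0\|\le Cg^{1/4}$.

Let $\nu=z\,\mu_f$, and let $R$ be the ratio in (\ref{I}) with $V=0$. By
(\ref{J}), $\log R=-g\s{\gamma'}{\gamma''}+O(gI)$. Also
$|R-1-\log R|\le(1+R)I^2$. So (\ref{free}) yields
\[
S_2(f)-S_1(f)^2=\iint(R-1)\,d\nu\,d\nu=-g\|n\|_2^2+O(g^2),\qquad
n=\int\widehat\gamma\,d\nu .
\]
Cutting the path at its visit to $y$ expresses $n(y)$ by means of two paths
issued from $y$. By (\ref{free}) again, $n=(Gf)^2+O(g)$ uniformly. Both functions
are bounded in $L^1$. Therefore
\[
\|n\|_2^2=\|Gf\|_4^4+O(g)=\|G_0f\|_4^4+O(g^{1/4}),
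\]
which proves e).

We also obtain the lower bound in d). By (\ref{covf}), (\ref{drho}) and lemma
\ref{cov},
\[
\Var\s1\ell\ge\alpha(1-Cg)\int_0^\infty te^{-t}\,\Tr(c_t)\,dt .
\]
For $t\le1$, (\ref{I}) and (\ref{pin}) give $c_{t/2}^2\le2c_t+Ct$ pointwise. As
$\|c_{t/2}\|\ge\frac12$, we get $\Tr(c_t)\ge\frac18-Cm(X)t$, and the bound
follows.

\section{Exponential moments}

\subsection{Many paths}

The next lemma says that a finite volume can only hold a limited number of paths
at a moderate cost. Its point is that the factor $2^{-j}$ does not depend on the
duration $\sigma$.

\begin{lemma}
\label{crowd}
Let $\sigma\le1$. Grow $j$ pieces of duration $\sigma$, each from a point
determined by the previous ones. Their total mass for the weight $z$ is at most
$e^{C(\sigma,g)m(X)}2^{-j}$.
\end{lemma}

\begin{proof}
Put $s=\sigma/2$, $\nu=\sum_ym(y)Q_{y,s}$, and
\[
\Psi(V)=\int(1-e^{-\s V{\gamma'}})\,\nu(d\gamma').
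\]
This is an increasing function of $V$ with values in $[0,2m(X)]$. Given $V$, call
$\gamma$ \textsl{fresh} if $\Psi(V+g\gamma)-\Psi(V)\ge\eta$. We claim that for
some $\eta=\eta(\sigma,g)>0$, and for all $V$ and $x$,
\begin{equation}
Q^V_{x,\sigma}[\gamma\text{ is not fresh}]\le\tfrac14 .\label{fresh}
\end{equation}
Apply this to each piece, with $V$ equal to $g$ times the sum of the previous
ones. At most $j_0=2m(X)/\eta$ pieces are fresh. Summing over the set of fresh
pieces bounds the total mass by $2^j8^{j_0}4^{-j}$, as required.

To prove (\ref{fresh}), set
\[
h(y)=Q_{y,s}[e^{-\s V\gamma}],\qquad
n=\int e^{-\s V{\gamma'}}\widehat{\gamma'}\,\nu(d\gamma').
\]
By (\ref{free}) and (\ref{one}), $Q_{y,u}[e^{-\s V\gamma}]\ge h(y)-Cg$ for
$u\le s$. Cutting $\gamma'$ at its visit to $y$ and using (\ref{free}) again, we
get $n\ge s(h^2-Cg)$. Ordering the two times gives
$\int\s\gamma{\gamma'}^2\nu(d\gamma')\le C[\gamma]$ when $|\gamma|\le1$. So for
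$0<r\le g$,
\begin{equation}
\Psi(V+g\gamma)-\Psi(V)\ge\Psi(V+r\gamma)-\Psi(V)\ge r\s n\gamma-Cr^2[\gamma].
\label{incr}
\end{equation}

We now work under $Q_{x,\sigma}$. For $u\le s$, the event
$\{h(\gamma(u))<\varepsilon,\ \s V\gamma\le4\}$ has mass at most
$C(\varepsilon+g)$, by (\ref{free}) applied to the pieces $[0,u]$ and $[u,u+s]$.
Fix $\varepsilon$ small, $R$ large, and then $g_0$ small. By Markov's
inequality, outside a set of mass $1/10$, a path with $\s V\gamma\le4$ satisfies
$[\gamma]\le R$ and spends a time at least $s/2$ in $\{h\ge\varepsilon\}$. For
such a path $\s n\gamma\ge s^2\varepsilon^2/4$. By (\ref{incr}) with $r$ small,
it is fresh for a suitable $\eta$.

Finally, by (\ref{exc}), the left side of (\ref{fresh}) is at most
$Cg+e^{1/10}(2e^{-4}+1/10)\le1/4$.
\end{proof}

In $S_n(1)$, cut each path of duration $t$ into $\lfloor t/\sigma\rfloor$ pieces
and a remainder, and place the remainders last. We obtain
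\[
S_n(1)\le e^{C(\sigma,g)m(X)}\Big(m(X)\int_0^\infty2^{2-t/\sigma}dt\Big)^n
\le e^{C(\sigma,g)m(X)}(6\sigma m(X))^n .
\]
Since $S_1(1)=m(X)$, the proof of part d) is complete.

\subsection{Long and short loops}

It remains to prove c). Let $|f|\le M$ with $M\ge1$, and define $\tau\le1/M$ by
$M\tau^{2-\theta}=1$. Write $\s f\ell=Y+Y'$, where $Y$ is the contribution of the
loops of duration at most $\tau$. By the Cauchy-Schwarz inequality, and since $M$
is arbitrary, it is enough to treat $Y$ and $Y'$ separately.

By (\ref{long}), $|\EE Y'|\le CM\tau^{1-\theta}m(X)$. Expand
$\prod(1+(e^{M|\gamma|}-1))$ over the long loops and apply Mecke's formula:
\[
\EE e^{Y'}\le\sum_{n\ge0}\frac{\alpha^n}{n!}\int z(\gamma^1+\dots+\gamma^n)
\prod_{i=1}^ne^{M|\gamma^i|}1_{\{|\gamma^i|>\tau\}}\mu(d\gamma^i).
\]
Take $\sigma=\tau/2$. Cut a loop of duration $t$ into
$\lfloor t/\sigma\rfloor-1$ pieces of duration $\sigma$ and a closing piece. The
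closing pieces are placed last, and each contributes $C\sigma^{-\theta}$. By
lemma \ref{crowd},
\[
\log\EE e^{Y'}\le C(\sigma,g)m(X)
+Cm(X)\sigma^{-\theta}\int_\tau^\infty e^{Mt}2^{-t/\sigma}\frac{dt}t .
\]
The integral converges because $\sigma\le1/(2M)$.

For $0\le r\le1$, weighting the gas by $e^{rY}$ amounts to multiplying $\mu$ by
$w_r=\exp(r\s f\gamma1_{\{|\gamma|\le\tau\}})$. Let $\EE^r$, $\rho^r_V$ and
$z_V^r$ refer to this new ensemble. Formula (\ref{logz}) still holds, and so does
(\ref{mecke}) with the extra factor $w_r$. The function
$D(r)=\sup_V\|\rho_V^r-\rho_V\|_\infty$ vanishes at $0$. It is continuous by the
proof of lemma \ref{cont}, since $|Y|\le M\s1\ell$. By (\ref{logz}),
$|\log(z_V^r/z_V)|\le gD(r)|\gamma|$. As long as $gD(r)\le1/10$, (\ref{long})
gives
\begin{equation}
\alpha\int_0^\infty e^{-t}\PP_t^{x,x}\big[|w_rz_V^r-z_V|\big]dt
\le CM\tau^{2-\theta}+CgD(r).\label{short}
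\end{equation}
So $D(r)\le C+CgD(r)$, whence $D(r)\le C$ and $gD(r)\le1/20$. By continuity this
holds for all $r\le1$. Now (\ref{short}) yields $|\EE^rY-\EE Y|\le CMm(X)$.
Integrating in $r$, we find $\log\EE e^{Y-\EE Y}\le CMm(X)$. Theorem \ref{main}
is proved.

\section{The case of continuous spaces}

\subsection{Finite volume}

Let $E$ be a compact metric space. Let $X_n\subset E$ be networks which satisfy
(H) with the same $K$ and $\theta<2$, and whose measures converge weakly to a non
zero finite measure. Here are some examples.

\begin{itemize}
\item[-] Lattice approximations of the $d$-dimensional torus, with
$A=(-\Delta_n)^{s/2}$ and $d/2<s\le2$. By Fourier series, (H) holds with
$\theta=d/s$, uniformly over the tori of side at least one. Brownian motion in
dimension three has $\theta=3/2$.
\item[-] The same lattices with arbitrary larger conductances, as (H) is
equivalent to a Nash inequality \cite{CKS}. No regularity of the coefficients is
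needed.
\item[-] Products of networks, for which the exponents add up. The graphs
approximating the Sierpinski gasket have $\theta=\log3/\log5$ \cite{Ba}. The
product of two gaskets and a circle has $\theta\approx1.87$.
\end{itemize}

\begin{corollary}
For all $\alpha>0$ and $g>0$, along a subsequence, the fields
$(\s f{\tl_n})_{f\in C(E)}$ converge in finite dimensional distributions,
together with their Laplace transforms. The limit has all exponential moments. It
is not the centered occupation field of a Poisson ensemble of symmetric Markov
loops. If $2\alpha$ is an integer, the fields $\phi_n$ also converge along a
subsequence, and their limit is not Gaussian.
\end{corollary}

\begin{proof}
Convergence follows from parts b) and c) of theorem \ref{main} and the
separability of $C(E)$. By d), $\s1\tl$ is not constant in the limit. For a
Poisson ensemble with a non zero Green operator $G'$, the Laplace transform
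$\det_2(I-MG')^{-\alpha}$ of this variable (see \cite{LJ}) blows up at
$M=1/\|G'\|$, whereas ours is finite everywhere. Finally, a Gaussian limit would
satisfy $S_j(1)=S_1(1)^j>0$ for all $j$, which contradicts d).
\end{proof}

Weighting by $e^{-b\s1\tl}$, we get the limit with counterterms $a_n+b$, for
every real $b$.

\subsection{Infinite volume}

Consider the first example above, on tori of integer side tending to infinity,
with mesh $1/n$. The counterterms $a_n$ are constants.

\begin{corollary}
Let $d/2<s\le2$, $\alpha>0$, $g>0$ and $b\in\mathbb R$. For the gas with
counterterm $a_n+b$, the fields $(\s f{\tl_n})_{f\in C_c(\mathbb R^d)}$ converge
along a subsequence, in finite dimensional distributions, to a translation
invariant field. For $b=0$ the correlation functions also converge along a
subsequence. If moreover $g$ is small, their limits satisfy $S_2\ne S_1^2$.
\end{corollary}

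\begin{proof}
We keep the centering of the case $b=0$. Let $|f|\le1$ be supported in a half
open unit cube, and let $f_i$ be its $m(X_n)$ integer translates. Then
$\exp\sum_i|\s{f_i}{\tl_n}|$ is at most the sum of
$\exp\s{\sum\pm f_i}{\tl_n}$ over all choices of signs. The density associated
with $b$ is at most $e^{-b\s1{\tl_n}}$, by Jensen's inequality. So by part c) the
expectation of $\exp\sum_i|\s{f_i}{\tl_n}|$ is at most $e^{C(b)m(X_n)}$. By
Jensen's inequality and translation invariance, the expectation of
$|\s f{\tl_n}|$ is at most $C(b)$. This gives tightness and equicontinuity in
$f$, and the first assertion follows.

The second one follows from b) and polarization. For the last, take a smooth
$f\ne0$ in e). Then
\[
\|G_0f\|_4\,\|f\|_{4/3}\ge\s f{G_0f}\ge\|f\|_2^4/\s f{(1+A)f},
\]
so $\|G_0f\|_4$ is bounded below uniformly in $n$.
\end{proof}

\subsubsection*{Final remarks:}

\begin{enumerate}
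\item[a)] The counterterm is obtained by a degree argument. We have not shown
that it is unique, nor that the whole sequence converges. Rotation invariance of
the limits on $\mathbb R^d$ is not proved either. In infinite volume, non
triviality is established only at weak coupling.

\item[b)] The restriction $\theta<2$ is the natural one. In dimension four the
free occupation field has infinite variance, and for $\alpha=\frac12$ the scaling
limits of the lattice model are Gaussian \cite{ADC}.

\item[c)] We have treated only the square of the occupation field. For a higher
power, adding a path changes more than the linear part of $H$, and formula
(\ref{coc}) would require a larger class of potentials.
\end{enumerate}

\end{document}
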